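\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{discuss}[thm]{Discussion}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\GG}{\mathcal G}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\frm}{\mathfrak m}

\begin{document}

\title{The sharp Severi inequality for subvarieties of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
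\subjclass{Primary 14J40, 14K12; Secondary 13A35, 13D40, 14J29}

\begin{abstract}
Let $X$ be an $n$-dimensional complex variety of general type which maps
birationally onto a subvariety of an abelian variety. We prove that
$\vol(K_X)\ge (n+1)!\,\chi(\omega_X)$ if no divisor of the canonical model
is contracted. The constant is optimal, and it replaces the constant
$\frac52 n!$ of Barja, Pardini and Stoppino. The proof applies a volume
estimate from Hilbert--Kunz theory to a Frobenius neighborhood of the
subvariety.

We conjecture that contracted divisors may be allowed. For surfaces we
prove this under a condition on rational curves, which holds whenever the
image is normal.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth complex projective variety of general type and of
dimension $n$, whose Albanese map is generically finite onto its image.
For minimal surfaces, Severi asserted that $K_X^2\ge4\chi(\omega_X)$.
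Manetti \cite{Ma} proved this for ample $K_X$, and Pardini \cite{Pa} proved
it in general. Barja and Zhang extended it to every dimension.

\vspace{2mm}\par\noindent
{\bf Theorem A (\cite{Ba,Zh}).}
One has $\vol(K_X)\ge 2\,n!\,\chi(\omega_X)$.

\vspace{2mm}
Equality occurs for double covers of abelian varieties. When the Albanese
map has degree one, Barja, Pardini and Stoppino obtained a larger constant.
See also \cite{Ji} for refinements of Theorem A.

\vspace{2mm}\par\noindent
{\bf Theorem B (\cite{BPS}).}
If $n\ge2$ and the Albanese map is birational onto its image, then
$\vol(K_X)\ge\frac52\,n!\,\chi(\omega_X)$.

\vspace{2mm}
To our knowledge, this is the best general bound so far. A smooth ample
divisor in an abelian variety has $\vol(K_X)=(n+1)!\,\chi(\omega_X)$, so the
gap between the bound and this example grows with $n$.

\vspace{2mm}\par\noindent
{\bf Problem C.}
Find the largest constant $c(n)$ such that
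$\vol(K_X)\ge c(n)\chi(\omega_X)$ whenever $X$ has a finite birational
morphism onto a subvariety of an abelian variety. Is finiteness needed?

\vspace{2mm}
For a smoothly embedded surface, $\Omega_X$ is globally generated. Hence
$c_1^2\ge c_2$, which means $K_X^2\ge6\chi(\omega_X)$. This argument is lost
when the morphism ramifies along a curve. We solve the first part of
Problem C in all dimensions, with arbitrary ramification. We answer the
second part only partially.

\vspace{2mm}
Section 1 collects the known results which we use.

Section 2 contains the key estimate, Theorem \ref{Key}. Its idea is taken
from Watanabe and Yoshida \cite[Theorem 2.2, Proposition 3.10]{WY}. They
bound a Hilbert--Kunz multiplicity by filtering the quotient by a Frobenius
power with an order function, applying Gorenstein duality, and comparing
lengths with volumes in a cube. We do the same for the quotient by the
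Frobenius power of the ideal of the subvariety. Duality determines the order
of the socle, and Kneser's addition theorem then controls all the other
orders. The use of isogenies of large degree goes back to \cite{Pa}.

In Section 3 we deduce the main result.

\vspace{2mm}\par\noindent
{\bf Theorem \ref{Main}.}
Let $X$ be a smooth complex projective variety of general type and of
dimension $n$, and let $a\colon X\to A$ be a morphism to an abelian variety
which is birational onto its image. If $a$ contracts no divisor of the
canonical model of $X$, then
\[
 \vol(K_X)\ge (n+1)!\,\chi(\omega_X).
\]

\noindent
Thus $c(n)=(n+1)!$. The full statement also gives a bound when divisors are
contracted. In addition, we obtain a sharp inequality of Castelnuovo type
for ample line bundles.

In Section 4 we conjecture that the hypothesis on divisors can be dropped,
and we prove the following case.

\vspace{2mm}\par\noindent
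{\bf Theorem \ref{Surf}.}
Let $X$ and $a$ be as above with $n=2$, but allow contracted curves. Let
$\Sigma$ be the union of the curves on the canonical model $Y$ along which
$a$ is not an immersion. Suppose that every connected component of $\Sigma$
which contains a rational curve is mapped to a point. Then
$K_Y^2\ge6\chi(\omega_X)$. In particular, this holds if $a(X)$ is normal.

\section{Preliminaries}

In Sections 1 and 2, $Y$ is a normal projective variety of dimension
$n\ge1$ over an algebraically closed field $k$, and $A$ is an abelian variety
of dimension $g$. We fix a morphism $a\colon Y\to A$ which is birational onto
its image $Z$. Put $r=g-n$. After multiplying $A$ by an elliptic curve, we
may assume that $r\ge1$. For a prime divisor $E$ on $Y$, we write $v_E$ for
its valuation and $\FF_E$ for the stalk of a sheaf $\FF$ at its generic
point. We put $x_+=\max\{x,0\}$.

\begin{defn}[cf.\ \cite{Ba}]
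The {\it continuous rank} of a Weil divisor $L$ on $Y$ is
\[
 h^0_a(L)=\min_{\eta\in\Pic^0(A)}h^0(Y,\OO_Y(L)\otimes a^*\eta).
\]
\end{defn}

Fix a general basis $\omega_1,\dots,\omega_g$ of the invariant $1$-forms on
$A$. The form $\theta=a^*(\omega_1\wedge\dots\wedge\omega_n)$ is nonzero, and
it defines an effective canonical divisor
\[
 K=\operatorname{div}\theta=\sum k_EE=K'+K''.
\]
Here $K''$ is the part whose components are {\it contracted}, that is,
satisfy $\dim a(E)<n-1$.

We need a uniform bound for sections, of the kind used in \cite{KM}.

\begin{lemma}\label{Count}
Let $H$ be very ample and put $e=H^n$. Let $\FF$ be a torsion-free sheaf of
rank one on $Y$, and put $d=c_1(\FF)\cdot H^{n-1}$. Then $h^0(\FF)=0$ if
$d<0$. If $d\ge0$, then
\[
 h^0(\FF)\le e\binom{\lfloor d/e\rfloor+n}{n}
 \le\frac{(d+ne)^n}{n!\,e^{n-1}}.
\]
\end{lemma}

\begin{proof}
The case $d<0$ is clear. If $n=1$, then $h^0(\FF)\le d+1$. If $n\ge2$, a
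general $H$ is a normal variety and $\FF|_H$ is torsion-free. Apply induction
to $h^0(\FF)\le\sum_{i=0}^{\lfloor d/e\rfloor}h^0(\FF(-iH)|_H)$.
\end{proof}

In the next two facts, $k$ has characteristic $p>0$ and $F$ is the absolute
Frobenius map. The Cartier operator $C$ on rational forms of top degree is
additive and satisfies $C(b^p\varphi)=bC(\varphi)$. In local coordinates it
sends $x^\gamma\bigwedge(dx_i/x_i)$ to $x^{\gamma/p}\bigwedge(dx_i/x_i)$ if
$p\mid\gamma$, and to zero otherwise. This formula gives the following.

\begin{fact}[cf.\ {\cite[Section 1.3]{BK}}]\label{Cartier}
\leavevmode
\begin{enumerate}
\item For $\varphi\ne0$, the least value of $v_E(C(b\varphi))$ with
$b\in\OO_{Y,E}$ is $\lfloor v_E(\varphi)/p\rfloor$.
\item The operator $C$ commutes with the Poincar\'e residue along a smooth
complete intersection in a smooth variety.
\item Put $\Omega=\omega_1\wedge\dots\wedge\omega_g$. The pairing
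$(h,h')\mapsto C(hh'\Omega)/\Omega$ on the vector bundle $F_*\OO_A$ is
perfect.
\end{enumerate}
\end{fact}

\begin{fact}\label{Flat}
Put $\PP=a^*F_*\OO_A$. For a Weil divisor $L$ and general
$\eta\in\Pic^0(A)$,
\[
 h^0(\PP\otimes\OO_Y(L)\otimes a^*\eta)=p^gh^0_a(L),\qquad
 \chi(\PP\otimes\OO_Y(L))=p^g\chi(\OO_Y(L)).
\]
\end{fact}

Indeed, $F_*\OO_A$ is the direct image of the Poincar\'e bundle restricted to
$A\times N$. Here $N\subset\Pic^0(A)$ is the kernel of the isogeny dual to
Frobenius, and it has length $p^g$; see \cite{Mu}. The cohomology sheaves of
the family $\OO_Y(L)\otimes a^*\eta$ are locally free and commute with base
change over a dense open subset of $\Pic^0(A)$. A general translate of $N$
lies in this subset, and both formulas follow.

\begin{thm}[Kneser \cite{Kn}]\label{Kneser}
Let $U,V$ be nonempty subsets of a finite abelian group, and let $S$ be the
stabilizer of $U+V$. Then $|U+V|\ge|U|+|V|-|S|$. In particular, in
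$(\bbZ/p)^m$ one has
\[
 |U+V|\ge\min\{p^m,\ |U|+|V|-p^{m-1}\}.
\]
\end{thm}

\begin{remark}\label{Red}
We shall reduce complex data modulo $p$. Spread out $Y$, $A$, $a$, the forms
$\omega_i$, and finitely many divisors, points and rational functions over a
finitely generated subring of $\mathbb C$. After shrinking the base, we
obtain fibers over $\overline{\mathbb F}_p$ for arbitrarily large $p$. These
preserve normality, birationality, the decomposition $K=K'+K''$, intersection
numbers, Euler characteristics, and the orders of the chosen functions. By
semicontinuity, $h^0_a(L)$ does not decrease. All constants implied by
$O(\cdot)$ depend only on the complex data.
\end{remark}

\section{Estimate of the continuous rank}

The purpose of this section is to prove the following estimate.

\begin{thm}\label{Key}
Let $k=\mathbb C$. For every Weil divisor $L$ and every ample divisor $H$ on
$Y$,
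\begin{equation}\label{KeyEq}
 h^0_a(L)\le\frac{1}{n!\,(H^n)^{n-1}}
 \int_0^1\bigl((L-tK')\cdot H^{n-1}\bigr)_+^n\,dt.
\end{equation}
\end{thm}

We need two lemmas. The first compares an order function on a discrete cube
with a single coordinate function.

\begin{lemma}\label{Volume}
Let $m\ge1$, and let $\rho\colon(\bbZ/p)^m\to\mathbb R_{\ge0}$ satisfy
$\rho(\alpha+\beta)\le\rho(\alpha)+\rho(\beta)$. Let $0\le M\le\max\rho$. If
$\phi\colon\mathbb R\to\mathbb R_{\ge0}$ is convex and nonincreasing, then
\[
 \frac1{p^m}\sum_\alpha\phi(\rho(\alpha))
 \le\int_0^1\phi(Mt)\,dt+\frac{2\phi(0)}p.
\]
\end{lemma}

\begin{proof}
List the elements of the group in nondecreasing order of $\rho$. For
$0\le i<p$, let $U_i$ consist of the first $(i+1)p^{m-1}$ elements, and let
$d_i$ be the maximum of $\rho$ on $U_i$. If $i+j<p$, then
$|U_i+U_j|\ge|U_{i+j}|$ by Theorem \ref{Kneser}. Hence $d_{i+j}\le d_i+d_j$.

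Put $s_j=d_0+\dots+d_j$. Summing $d_j\le d_i+d_{j-i}$ over $i$ gives
$(j+1)d_j\le2s_j$. It follows that $s_j/(j(j+1))$ is nonincreasing for
$j\ge1$, and that $s_{p-1}\ge pM/2$. Thus, with $e_i=iM/(p-1)$,
\[
 d_0+\dots+d_j\ge e_0+\dots+e_j\qquad(0\le j<p).
\]
We finish by the usual majorization argument. Let $-\lambda_i$ be the right
derivative of $\phi$ at $d_i$. Then $\lambda_0\ge\lambda_1\ge\dots\ge0$, so
convexity and summation by parts give
\[
 \sum_i\phi(e_i)-\sum_i\phi(d_i)\ge\sum_i\lambda_i(d_i-e_i)\ge0.
\]
Since $\rho\ge d_i$ outside $U_i$, the mean of $\phi\circ\rho$ is at most
$(\phi(0)+\sum_i\phi(e_i))/p$. Finally,
$\sum_i\phi(e_i)\le\phi(0)+(p-1)\int_0^1\phi(Mt)\,dt$.
\end{proof}

Now let $k$ have characteristic $p$. We construct a filtration of the sheaf
of algebras $\PP$. Let $\varepsilon\colon\PP\to F_*\OO_Y$ be the natural map.
Its image $\BB$ is the subring generated by the $p$-th powers and the
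functions coming from $Z$.

In the basis of invariant vector fields dual to the $\omega_i$, let
$D_1,\dots,D_r$ be the last $r$ members. They act on $\PP$ as commuting
$\OO_Y$-linear derivations. Put $\Pi=\{0,\dots,p-1\}^r$ and
$\sigma=(p-1,\dots,p-1)$. By Leibniz' rule,
\[
 \tau\colon\PP\longrightarrow
 (F_*\OO_Y)[T_1,\dots,T_r]/(T_1^p,\dots,T_r^p),\qquad
 \tau(h)=\sum_{\alpha\in\Pi}\frac{\varepsilon(D^\alpha h)}{\alpha!}\,T^\alpha
\]
is a homomorphism of $\OO_Y$-algebras.

Let $\xi$ be the generic point of $Z$, and let $f_1,\dots,f_r$ be a regular
system of parameters of $\OO_{A,\xi}$. As $k(Y)=k(Z)$, the generic stalk of
$\PP$ is the Artinian Gorenstein local ring
\[
 (P,\frm)=\OO_{A,\xi}/(f_1^p,\dots,f_r^p),
\]
with residue field $k(Y)$. Put $J=\det(D_if_j)|_Z$, and let $\theta_0$ be the
residue of $\Omega/(f_1\cdots f_r)$. With a suitable sign convention,
$\theta=J\theta_0$, so $J\ne0$. Hence, at the generic point, $\tau$ is
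surjective on residue fields and on cotangent spaces. Both rings have length
$p^r$, so $\tau$ is generically an isomorphism. It is injective because $\PP$
is locally free.

Order the monomials by degree and then lexicographically, with
$T_1<\dots<T_r$. Consider the sections $h$ such that $\tau(h)$ contains no
monomial smaller than $T^\alpha$. Let $\GG_\alpha\subset F_*\OO_Y$ be the
sheaf of their coefficients of $T^\alpha$. Then $\PP$ has a filtration whose
quotients are the coherent sheaves $\GG_\alpha$, $\alpha\in\Pi$. Note that
$\GG_0=\BB$.

\begin{lemma}\label{Dual}
Let $E$ be a prime divisor on $Y$.
\begin{enumerate}
\item If $\alpha,\beta,\gamma\in\Pi$ and $\gamma\le\alpha+\beta$
componentwise, then $\GG_\alpha\GG_\beta\subset\GG_\gamma$.
\item $\GG_{\sigma,E}=\{c\in k(Y)\mid v_E(C(bc\,\theta))\ge k_E
\text{ for all }b\in\BB_E\}$.
\item Every $\GG_{\alpha,E}$ contains all $c$ with $v_E(c)\ge pk_E$.
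\end{enumerate}
\end{lemma}

\begin{proof}
(1) Multiplication of initial terms proves the case $\gamma=\alpha+\beta$. It
remains to show that $\GG_\alpha$ grows when a positive coordinate $\alpha_i$
is lowered by one.

Let $h\in\frm^j$. We claim that the part of degree $j-1$ of $\tau(D_ih)$ is
obtained from the part of degree $j$ of $\tau(h)$ by $\partial/\partial T_i$.
For the coefficient of $T^\gamma$ with $\gamma_i<p-1$, this is the definition
of $\tau$. If $\gamma_i=p-1$, then $D^\gamma D_i$ is a product of fewer than
$j$ derivations, since $D_i^p$ is a derivation. In that case both
coefficients vanish. Thus, if $\tau(h)$ has initial term $cT^\alpha$, then
$\tau(D_ih)$ has initial term $\alpha_icT^\alpha/T_i$.

(2) This is a form of Fedder's computation \cite{Fe}. An element of the socle
of $P$ can be written as $h=u(f_1\cdots f_r)^{p-1}$. Modulo $p$-th powers of
the variables, the product of the $(p-1)$-th powers of $r$ linear forms is
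$\det^{p-1}T^\sigma$. Hence $\tau(h)=cT^\sigma$ with $c=u|_Z\,J^{p-1}$.

Let $\lambda\colon\PP\to\OO_Y$ be the pullback of
$h\mapsto C(h\Omega)/\Omega$. Taking residues in
\[
 C\Bigl(\frac{u\,\Omega}{f_1\cdots f_r}\Bigr)=\frac{C(h\Omega)}{f_1\cdots f_r}
\]
gives $C(u|_Z\,\theta_0)=\lambda(h)\theta_0$. After multiplication by $J$,
this reads $C(c\,\theta)=\lambda(h)\theta$. By Fact \ref{Cartier}(3), $h$
lies in $\PP_E$ if and only if $\lambda(hh')\in\OO_{Y,E}$ for all
$h'\in\PP_E$. Since $\tau(hh')=\varepsilon(h')cT^\sigma$, this is the stated
condition.

(3) By (1), $\GG_\sigma\subset\GG_\alpha$. Now apply (2) and
Fact \ref{Cartier}(1).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Key}]
The right-hand side of (\ref{KeyEq}) does not change when $H$ is scaled, so
let $H$ be very ample. For each component $E$ of $K'$, the ring $\OO_{Y,E}$
is a localization of the normalization of $\OO_{Z,a(E)}$. Choose a nonzero
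element $\delta_E$ of the conductor of that normalization. We reduce these
data modulo $p$ as in Remark \ref{Red}.

Writing a fraction $b/s$ as $bs^{p-1}/s^p$, we see that
$\delta_E\OO_{Y,E}\subset\BB_E$. By Lemma \ref{Dual}(2) and
Fact \ref{Cartier}(1), every $c\in\GG_{\sigma,E}$ therefore satisfies
\begin{equation}\label{Top}
 v_E(c)\ge pk_E-k_E-v_E(\delta_E).
\end{equation}
Let $\rho_E(\alpha)$ be the least value of $v_E$ on $\GG_{\alpha,E}$, and put
\[
 R_\alpha=\sum_{E\subset K'}\rho_E(\alpha)E,\qquad
 \rho(\alpha)=R_\alpha\cdot H^{n-1}.
\]
Identify $\Pi$ with $(\bbZ/p)^r$. The sum of $\alpha$ and $\beta$ modulo $p$
is componentwise at most their ordinary sum. Hence $\rho$ is subadditive by
Lemma \ref{Dual}(1). By (\ref{Top}),
$\rho(\sigma)\ge pK'\cdot H^{n-1}-O(1)$.

Over the smooth locus of $Y$, the sheaf
$\GG_\alpha\otimes\OO_Y(L)\otimes a^*\eta$ is contained in
$F_*(\OO_Y(pL-R_\alpha)\otimes a^*\eta^{p})$. Sections of the latter sheaf
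extend to $Y$ by normality. Thus Fact \ref{Flat} and Lemma \ref{Count} give
\[
 p^{n+r}h^0_a(L)\le\sum_{\alpha\in\Pi}
 \frac{(pL\cdot H^{n-1}-\rho(\alpha))_+^n}{n!\,(H^n)^{n-1}}+O(p^{n+r-1}).
\]
Apply Lemma \ref{Volume} with $\phi(x)=(pL\cdot H^{n-1}-x)_+^n$ and
$M=\rho(\sigma)$. Dividing by $p^{n+r}$, we obtain (\ref{KeyEq}) with an
error $O(1/p)$. Now let $p\to\infty$.
\end{proof}

\section{Lower bounds for the canonical volume}

We now work over $\mathbb C$. Let $X$ be a smooth projective variety of
general type and of dimension $n$, and let $a\colon X\to A$ be birational
onto its image. By \cite{BCHM}, $X$ has a canonical model $Y$. It has
canonical, hence rational, singularities, so $a$ induces a morphism $Y\to A$.
We denote this morphism by $a$ as well, and we write $K=K'+K''$ on $Y$ as in
Section 1.

\begin{thm}\label{Main}
Put $\beta=K''\cdot K^{n-1}/K^n\in[0,1]$.
\begin{enumerate}
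\item One has
$(1+\beta+\dots+\beta^n)\vol(K_X)\ge(n+1)!\,\chi(\omega_X)$.
\item If $a$ contracts no divisor of $Y$, then
$\vol(K_X)\ge(n+1)!\,\chi(\omega_X)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{Finite}
The inequality $\vol(K_X)\ge(n+1)!\,\chi(\omega_X)$ holds if the
normalization of $a(X)$ has canonical singularities. In particular, it holds
if $a\colon X\to A$ is finite.
\end{cor}

\begin{proof}[\bf Proof of Theorem \ref{Main} and Corollary \ref{Finite}]
The generic vanishing theorem \cite{GL} says that
$H^i(X,\omega_X\otimes a^*\eta)=0$ for $i>0$ and general $\eta\in\Pic^0(A)$.
As $Y$ has canonical singularities, it follows that
$h^0_a(K)=\chi(\omega_X)$. Also, $K$ is ample and $K^n=\vol(K_X)$. Apply
Theorem \ref{Key} with $L=K$ and with $H$ a multiple of $K$. We get
\[
 \chi(\omega_X)\le\frac{K^n}{n!}\int_0^1\bigl(1-t(1-\beta)\bigr)^n\,dt
 =\frac{K^n}{(n+1)!}\,(1+\beta+\dots+\beta^n).
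\]
This proves (1), and (2) is the case $K''=0$.

The map from a model with canonical singularities to $Y$ is a birational
contraction. In the situation of the corollary, every divisor of $Y$ is
therefore a divisor on the normalization of $a(X)$. So (2) applies.
\end{proof}

\begin{exam}\label{Sharp}
Let $X$ be a smooth ample divisor in an abelian variety of dimension $n+1$.
Then $K_X^n=X^{n+1}$ and $\chi(\omega_X)=X^{n+1}/(n+1)!$. Hence $c(n)=(n+1)!$
in Problem C.

The constant cannot be improved by prescribing the codimension. Let
$W\subset A$ be smooth of dimension $n+1$, let $H$ be ample on $W$, and let
$X\in|mH|$ be smooth. As $m\to\infty$, we have $K_X^n\sim m^{n+1}H^{n+1}$ and
$\chi(\omega_X)\sim m^{n+1}H^{n+1}/(n+1)!$.
\end{exam}

Theorem \ref{Key} with $H=L$ gives an inequality of Castelnuovo type.

\begin{cor}\label{Cast}
Let $Y$ be a normal projective variety of dimension $n$, and let
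$a\colon Y\to A$ be finite and birational onto its image. If $L$ is ample and
$K_Y\cdot L^{n-1}\ge L^n$, then
\[
 h^0_a(L)\le\frac{(L^n)^2}{(n+1)!\;K_Y\cdot L^{n-1}}.
\]
In particular, if $Y$ is a curve and $0<\deg L\le2g(Y)-2$, then
$h^0_a(L)\le(\deg L)^2/(4g(Y)-4)$.
\end{cor}

Equality holds when $L$ is the restriction of an ample divisor $L_0$ on $A$
and $Y$ is a smooth member of $|mL_0|$.

\section{A generalization to morphisms which contract divisors}

We keep the notation of Section 3.

\begin{conj}\label{Conj}
The inequality $\vol(K_X)\ge(n+1)!\,\chi(\omega_X)$ holds whenever $a$ is
birational onto its image.
\end{conj}

From now on $n=2$, so $Y$ has only rational double points. Let $\Sigma$ be
the union of the curves on $Y$ at whose general point $a$ is not an
immersion. It lies in the support of $K$ and contains all contracted curves.

\begin{thm}\label{Surf}
Suppose that every connected component of $\Sigma$ which contains a rational
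curve is mapped to a point. Then $K^2\ge6\chi(\omega_X)$. In particular, this
holds if $a(X)$ is normal, or if $Y$ contains no rational curve.
\end{thm}

\begin{remark}
For a normal ample divisor in an abelian threefold, this also follows from
Laufer's formula and Enokizono's inequality \cite{En} for hypersurface
singularities.
\end{remark}

We shall use the following result.

\begin{fact}[{\cite[Theorem 2.2]{Su}}]\label{Sun}
Let $\NN$ be a line bundle on a smooth projective curve of positive genus in
characteristic $p$. Then $F_*\NN$ is semistable. Hence a subsheaf of rank $j$
has Euler characteristic at most $(j/p)\chi(\NN)$.
\end{fact}

\begin{proof}[\bf Proof of Theorem \ref{Surf}]
Let $\Sigma_1$ be the union of the connected components of $\Sigma$ which are
mapped to points, and put $\Sigma_2=\Sigma\setminus\Sigma_1$. Write
$K=K_1+K_2+\Gamma$, where $K_i$ is the part supported on $\Sigma_i$. Put
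$\kappa_E=K\cdot E$, which is a positive integer. The intersection form on
$\Sigma_1$ is negative definite. So there is an effective
$\mathbb Q$-divisor $B=\sum b_EE$ supported on $\Sigma_1$ such that
$B\cdot E=-\kappa_E$ for $E\subset\Sigma_1$. Since $B$ does not meet
$\Sigma_2$,
\begin{equation}\label{B}
 B^2=-K\cdot B,\qquad B\cdot\Gamma=K\cdot B+K\cdot K_1.
\end{equation}
The choices in Claims 1 and 2 below are made over $\mathbb C$, and then
everything is reduced modulo $p$.

\begin{description}
\item[Claim 1] At the generic points of $\Gamma$, we have
$\GG_\alpha=F_*\OO_Y(-\alpha_r\Gamma)$.
\end{description}

On the locus where $a$ is an immersion, the general form $\omega_1$ has only
finitely many zeros. So the linear system of the forms
$\omega_1\wedge\omega$ has no fixed curve outside $\Sigma$. Since the basis is
general, no component $E$ of $\Gamma$ is mapped into the singular locus of
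$Z$, and $\omega_1\wedge\omega_g$ does not vanish along $E$.

Thus $\BB_E=\OO_{Y,E}$, and $Z$ has local equations whose differentials along
$Z$ are
\[
 \omega_j-c'_j\omega_1-c_j\omega_g\qquad(2\le j<g).
\]
Here $\theta=c_2\,\omega_1\wedge\omega_g$, so $c_2$ is a local equation of
$\Gamma$. Under $\tau$, these equations have the initial terms $-c_2T_r$ and
$T_1,\dots,T_{r-1}$. Hence $c_2^{\alpha_r}\OO_{Y,E}\subset\GG_{\alpha,E}$ for
all $\alpha$. Conversely, Lemma \ref{Dual} and Fact \ref{Cartier}(1) give
\[
 c_2^{\,p-1-\alpha_r}\GG_{\alpha,E}\subset\GG_{\sigma,E}=c_2^{\,p-1}\OO_{Y,E}.
\]
This proves Claim 1.

\vspace{2mm}
Next let $E\subset\Sigma$, and fix a rational function $\pi$ with
$v_E(\pi)=1$. For a general point $y\in E$ and $c\in k(Y)^\times$, let $w(c)$
be the order at $y$ of $(c/\pi^{v_E(c)})|_E$. For
$(\alpha,u)\in(\bbZ/p)^{r+1}$, put
\[
 \rho_E(\alpha,u)=\min\{v_E(c)\mid 0\ne c\in\GG_{\alpha,E},\
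 w(c)\equiv u\bmod p\}.
\]
By Lemma \ref{Dual}, this function is subadditive and takes values in
$[0,pk_E]$. Put $z_*=(\sigma,-1)=(-1,\dots,-1)$.

\begin{description}
\item[Claim 2] $\rho_E(z_*)\ge pk_E-O(1)$.
\end{description}

Since $k(Z)=k(Y)$, the local ring of $Z$ at the center of $v_E$ contains
finitely many elements whose values are positive with greatest common divisor
one. As $y$ is general, $w$ vanishes on them. So there is a constant $j_0$
such that, for each $j\ge j_0$, some $b\in\BB_E$ has $v_E(b)=j$ and $w(b)=0$.

Let $c\in\GG_{\sigma,E}$ with $w(c)\equiv-1$. Choose such an element $b$ with
$j_0\le j<j_0+p$ and $v_E(c)+j+k_E+1=mp$ for some integer $m$. Then
$\pi^{-mp}bc\,\theta$ has a simple pole along $E$. Its residue has order
$\equiv-1$ at $y$, so the residue is not killed by $C$. By
Fact \ref{Cartier}(2), $v_E(C(bc\,\theta))=m-1$. Lemma \ref{Dual}(2) gives
$m-1\ge k_E$, and hence $v_E(c)\ge pk_E-k_E-j_0$.

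\begin{description}
\item[Claim 3] The mean of $\rho_E$ over
$W=\{(\alpha,u)\in\Pi\times\bbZ\mid 0\le u\le(p-\alpha_r)\kappa_E\}$
is at least $pk_E/3-O(1)$.
\end{description}

Up to $O(p)$ repeated or superfluous points, the pairs $(\alpha_r,u)$ which
occur in $W$ are
\[
 \bigl(m_0,\ im_1+(i+1)m_2\bigr),\qquad
 0\le i<\kappa_E,\quad m_j\ge0,\quad m_0+m_1+m_2=p.
\]
The three cyclic permutations of $(m_0,m_1,m_2)$ give three pairs whose sum
is zero modulo $p$. Choose $i$ and $(m_0,m_1,m_2)$ uniformly at random.
Complete the first two pairs by independent uniform coordinates
$\alpha_1,\dots,\alpha_{r-1}$. Complete the third pair so that the resulting
points satisfy $z_1+z_2+z_3\equiv0$. Then
\[
 \rho_E(z_1)+\rho_E(z_2)+\rho_E(z_3+z_*)\ge\rho_E(z_*).
\]
Each of $z_1$, $z_2$ and $z_3+z_*$ is distributed modulo $p$ like a uniform
point of $W$, up to an event of probability $O(1/p)$. Since $\rho_E=O(p)$,
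taking means and using Claim 2 proves Claim 3.

\vspace{2mm}
We now estimate $\chi(\GG_\alpha\otimes\OO_Y(K))$. By Fact \ref{Flat}, its
mean over $\alpha\in\Pi$ is $p^2\chi(\omega_X)$. Put $t=\alpha_r/p$, and
consider the nondecreasing family of divisors
\[
 \Delta_s=\lfloor p(sK+(s-t)B)\rfloor\qquad(0\le s\le1).
\]
Refine it to a chain of $O(p)$ divisors $\Delta$, in which each step adds one
prime curve. We obtain a descending chain of sheaves
\[
 (\GG_\alpha\cap F_*\OO_Y(-\Delta))\otimes\OO_Y(K)\subset F_*\OO_Y(pK-\Delta).
\]
As $\Delta_0\le0$, the first sheaf is $\GG_\alpha\otimes\OO_Y(K)$. As
$\Delta_1\ge pK$, Lemma \ref{Dual}(3) shows that the last one has finite
colength in $F_*\OO_Y(pK-\Delta_1)$. The Riemann--Roch formula holds on $Y$
with a bounded correction. So the last sheaf has Euler characteristic at most
$p^2(1-t)^2B^2/2+O(p)$, and the mean of this bound is $p^2B^2/6+O(p)$.

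Consider a step which adds $E$ at the parameter $s$, and let $\ell$ be the
coefficient of $E$ before the step. The quotient $\QQ$ at this step is a
subsheaf of $F_*\NN$, where $\NN=\OO_Y(pK-\Delta)/\OO_Y(pK-\Delta-E)$ is
torsion-free of rank one on $E$. By Riemann--Roch,
\[
 \chi(\NN)=d+O(1),\qquad d=p\bigl((1-s)K-(s-t)B\bigr)\cdot E.
\]
Moreover, $\NN$ embeds with bounded colength in a line bundle on the
normalization of $E$. If $E\subset\Sigma$, the order $u$ at $y$ of any
nonzero rational section of $\QQ$ satisfies
\begin{equation}\label{Ord}
 \rho_E(\alpha,u)\le\ell.
\end{equation}
We sum $\chi(\QQ)$ over the steps and take the mean over $\alpha$. There are
three cases.

\vspace{2mm}\noindent
(a) $E\subset\Gamma$. By Claim 1, $\QQ$ is zero for $\ell<\alpha_rk_E$, and it
has finite colength in $F_*\NN$ otherwise. All the components of $\Gamma$
together contribute at most
\[
 p^2\int_t^1\bigl((1-s)K-(s-t)B\bigr)\cdot\Gamma\,ds+O(p).
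\]
The mean of this bound is $p^2(K-B)\cdot\Gamma/6+O(p)$.

\vspace{2mm}\noindent
(b) $E\subset\Sigma_2$. Here $E$ is not rational, and
$d=(pk_E-\ell)\kappa_E/k_E+O(1)$ with $0\le\ell<pk_E$. The dimension of a
$k(E)^p$-subspace of $k(E)$ is the number of residues modulo $p$ of its orders
at $y$. So the rank of $\QQ$ is at most the number of $u\in\bbZ/p$ satisfying
(\ref{Ord}). By Fact \ref{Sun}, the curve $E$ contributes at most
\[
 \frac1p\sum_{u\in\bbZ/p}\frac{\kappa_E}{2k_E}
 \bigl(pk_E-\rho_E(\alpha,u)\bigr)_+^2+O(p).
\]
By Lemma \ref{Volume} with $m=r+1$ and by Claim 2, the mean is at most
$p^2k_E\kappa_E/6+O(p)$.

\vspace{2mm}\noindent
(c) $E\subset\Sigma_1$. Here $d=(p-\alpha_r)\kappa_E$ does not depend on the
step. Counting orders at $y$, we see that $\chi(\QQ)\le h^0(\QQ)$ is at most
the number of integers $u\in[0,d+O(1)]$ satisfying (\ref{Ord}). The
coefficient of $E$ increases from a nonpositive value to
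$\lfloor p(k_E+(1-t)b_E)\rfloor$. Hence $E$ contributes at most
\[
 \sum_{u=0}^{d}\bigl(p(k_E+(1-t)b_E)-\rho_E(\alpha,u)\bigr)+O(p).
\]
We have $|W|=p^{r+1}\kappa_E/2+O(p^r)$. By Claim 3, the mean is at most
\[
 p^2\kappa_E\Bigl(\frac{k_E}2+\frac{b_E}3-\frac{k_E}6\Bigr)+O(p)
 =\frac{p^2\kappa_E(k_E+b_E)}3+O(p).
\]

Add these bounds, divide by $p^2$, and let $p\to\infty$. We obtain
\[
 6\chi(\omega_X)\le B^2+(K-B)\cdot\Gamma+K\cdot K_2+2K\cdot(K_1+B).
\]
By (\ref{B}), the right-hand side is $K\cdot(\Gamma+K_1+K_2)=K^2$.

Finally, if $a(X)$ is normal, then $a$ is an isomorphism outside its
contracted curves. Thus $\Sigma=\Sigma_1$, and the hypothesis holds.
\end{proof}

\begin{discuss}
We have not proved Conjecture \ref{Conj} in general. For surfaces, the
remaining case is that in which a fiber containing a rational curve meets a
noncontracted component of $\Sigma$. Then $B$ meets that component, and the
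degree $d$ in case (b) acquires a term which we cannot control. For $n\ge3$
and $\beta>0$, we only have Theorem \ref{Main}(1). It is stronger than
Theorem B precisely when $1+\beta+\dots+\beta^n<\frac25(n+1)$.
\end{discuss}

\begin{thebibliography}{BCHM}

\bibitem[Ba]{Ba} M.~A. Barja,
{\it Generalized Clifford--Severi inequality and the volume of irregular
varieties}, Duke Math. J. {\bf 164} (2015).

\bibitem[BPS]{BPS} M.~A. Barja, R. Pardini and L. Stoppino,
{\it Linear systems on irregular varieties},
J. Inst. Math. Jussieu {\bf 19} (2020).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan,
{\it Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. {\bf 23} (2010).

\bibitem[BK]{BK} M. Brion and S. Kumar,
{\it Frobenius splitting methods in geometry and representation theory},
Birkh\"auser, 2005.

\bibitem[En]{En} M. Enokizono,
{\it Durfee-type inequality for hypersurface surface singularities},
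arXiv:1704.08807.

\bibitem[Fe]{Fe} R. Fedder,
{\it $F$-purity and rational singularity},
Trans. Amer. Math. Soc. {\bf 278} (1983).

\bibitem[GL]{GL} M. Green and R. Lazarsfeld,
{\it Deformation theory, generic vanishing theorems, and some conjectures of
Enriques, Catanese and Beauville}, Invent. Math. {\bf 90} (1987).

\bibitem[Ji]{Ji} Z. Jiang,
{\it On Severi type inequalities}, Math. Ann. {\bf 379} (2021).

\bibitem[Kn]{Kn} M. Kneser,
{\it Absch\"atzung der asymptotischen Dichte von Summenmengen},
Math. Z. {\bf 58} (1953).

\bibitem[KM]{KM} J. Koll\'ar and T. Matsusaka,
{\it Riemann--Roch type inequalities}, Amer. J. Math. {\bf 105} (1983).

\bibitem[Ma]{Ma} M. Manetti,
{\it Surfaces of Albanese general type and the Severi conjecture},
Math. Nachr. {\bf 261/262} (2003).

\bibitem[Mu]{Mu} S. Mukai,
{\it Duality between $D(X)$ and $D(\hat X)$ with its application to Picard
sheaves}, Nagoya Math. J. {\bf 81} (1981).

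\bibitem[Pa]{Pa} R. Pardini,
{\it The Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese
dimension}, Invent. Math. {\bf 159} (2005).

\bibitem[Su]{Su} X. Sun,
{\it Direct images of bundles under Frobenius morphism},
Invent. Math. {\bf 173} (2008).

\bibitem[WY]{WY} K.-i. Watanabe and K.-i. Yoshida,
{\it Hilbert-Kunz multiplicity of three-dimensional local rings},
Nagoya Math. J. {\bf 177} (2005). Numbering follows the arXiv version of
July 2003.

\bibitem[Zh]{Zh} T. Zhang,
{\it Severi inequality for varieties of maximal Albanese dimension},
Math. Ann. {\bf 359} (2014).

\end{thebibliography}

\end{document}
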